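\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

\title[Closed surgery for free groups]{Surgery on closed $4$-manifolds with free
fundamental group and arbitrary intersection form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

Topological surgery in dimension $4$ rests on Freedman's disk embedding theorem
\cite{F}, \cite{FQ}, which holds when the fundamental group is good; see \cite{FT},
\cite{KQ}, \cite{Kr} for the groups known to be good. According to the recent preprint
\cite{O1}, non-abelian free groups are not good. Its companion \cite[\S 2]{O2} presents
an unsolvable surgery problem with free fundamental group, hyperbolic kernel and non-empty
boundary. This leaves open the case of \emph{closed} manifolds with free fundamental group.
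Krushkal and Lee \cite{KL} proved that surgery can be completed in this case if the
intersection form of the target is extended from the integers. We show that no condition on
the form is needed. Manifolds are topological throughout, and Poincar\'e complexes are
finite and connected.

\begin{theorem}\label{surgery}
Every $4$-dimensional Poincar\'e complex $X$ with free fundamental group, orientable or not,
is homotopy equivalent to a closed $4$-manifold. Moreover, every degree $1$ normal map
$f\colon M\to X$ from a closed $4$-manifold, with trivial Wall obstruction, is normally
bordant to a homotopy equivalence.
\end{theorem}

The first assertion was known for extended forms, for cyclic groups \cite[\S 10.7]{FQ}, and
after adding copies of $S^2\times S^2$ to $X$. Hegenbarth and Repov\v{s} conjectured it in
the weaker form in which ANR homology manifolds are allowed \cite[Conjecture 4.4]{HR}.

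The manifolds we construct have a simple description. Let $F$ be a free group of finite
rank, let $w\colon F\to\{\pm1\}$ be a homomorphism, and let $H$ be the $4$-dimensional
$1$-handlebody with fundamental group $F$ and orientation character $w$. By a
\emph{twisted sum} we mean a closed manifold
\[ N=(H\,\natural\, W_1)\cup_\partial (H\,\natural\, W_2) \]
such that both halves carry $\pi_1(N)$ isomorphically, each $W_i$ is simply-connected with
boundary a connected sum of lens spaces, and $b_2(W_2)\leq 1$.

\begin{theorem}\label{splitting}
Every nonsingular $w$-hermitian form on a finitely generated free $\Z[F]$-module is the
intersection form of a twisted sum. Every closed orientable $4$-manifold with free
fundamental group is $s$-cobordant to a twisted sum.

The $s$-cobordism classes of closed oriented $4$-manifolds with fundamental group $F$
correspond bijectively to pairs $(\lambda,\kappa)$. Here $\lambda$ is a nonsingular hermitian
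form over $\Z[F]$, up to isometry and automorphisms of $F$. The Kirby--Siebenmann invariant
$\kappa\in\Z/2$ is arbitrary if $\lambda$ is odd, and equals
$\operatorname{sign}(\lambda\otimes\Z)/8$ if $\lambda$ is even.
\end{theorem}

For extended forms, \cite{KL} gives an $s$-cobordism to a connected sum of copies of
$S^1\times S^3$ and a simply-connected manifold. That conclusion fails for general forms
\cite{HT}, and twisted sums take the place of connected sums. We do not know whether the
$s$-cobordisms in theorem \ref{splitting} are products. Besides the example with boundary,
\cite{O2} gives a closed Poincar\'e complex with no manifold model, so by that work neither
``closed'' nor ``free'' can be omitted from theorem \ref{surgery}. Our proofs do not use
\cite{O1} or \cite{O2}.

Here is the plan of the argument, most of which is algebraic. Over a field $k$ every
nonsingular hermitian form over $k[F]$ turns out to be extended, and any two ways of
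extending it are related by elementary moves. The main move, a \emph{slide}, multiplies an
orthogonal summand by a group element. Using $k=\Q$ and $k={\mathbb F}_p$, we show that
rational slides can remove any one prime $p$ from the denominators. They introduce new primes,
but weak approximation keeps the form within one slide of an extended form at each of these.
In the end the given form is obtained by sliding a single vector, by a group element $g_q$
which depends on the prime $q$. This is easy to imitate geometrically. Two simply-connected
manifolds are glued along lens spaces, one for each relevant prime $q$, after the $q$-th lens
space has been carried around the loop $g_q$. The resulting manifold has a simply-connected
submanifold which supports all normal invariants, and surgery is done there.

As in \cite{KL}, the disk embedding theorem is needed only for the trivial group. That the
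intersection form determines the homotopy type is due to Hillman \cite{Hi} (see also
\cite{CH}). The uniqueness part of the classification in theorem \ref{splitting} is due to
Hambleton, Kreck and Teichner \cite{HKT}. Our contribution is existence. Cutting a module
along the edges of a tree goes back to Waldhausen \cite{Wd} and Cappell \cite{Ca}. For $F=\Z$,
lemmas \ref{exist} and \ref{connect} are close to classical facts about hermitian Laurent
polynomial matrices \cite{Dj} and the factorization of polynomial loops \cite{PS}. We also use
the gluing of lattices along discriminant forms \cite{Ni}, and a case of Boyer's realization
theorem \cite{Bo}.

\medskip
\noindent
{\bf Remark.} The theorems do not reduce to the case of cyclic groups. Let $F$ be free on
$s,t$, let $w$ be trivial, and put $\gamma=s-s^{-1}+t-t^{-1}$. The hermitian matrix
\[ \begin{pmatrix} 25 & 7+5\gamma\\ 7-5\gamma & 2-\gamma^2\end{pmatrix} \]
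has commuting entries and determinant $1$. It is the Gram matrix of $(5,10)$ and
$(1+\gamma,3+2\gamma)$ for $1/5$ times the standard form on $\Z[F]^2$. These vectors span
$L=5\Z[F]^2+z\Z[F]$, where $z=(1,-2)+(1,2)\gamma$. The coefficient of $1\in F$ makes $L$ a
positive definite lattice over $\Z$.

If $\alpha\neq0$ mod $5$, then $z\alpha$ mod $5$ has a non-zero multiple of $(1,2)$ as its
coefficient at three or more vertices of the Cayley tree, namely the outer neighbors of an
extreme point of the support of $\alpha$ mod $5$. So non-zero vectors of $L$ have square at
least $3$, and a vector of square $5$ lies in a single summand of any orthogonal
decomposition. The translates of $(5,0)$, $(0,5)$ and $z$ have square $5$, span $L$, and are
connected by non-zero inner products. Hence $L$ is indecomposable over $\Z$. In particular it
is not an orthogonal sum of forms induced from proper subgroups of $F$.

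\medskip

We begin with the algebraic preliminaries. Fix $F$ and $w$; by \cite{F} we may assume that
$F$ is non-trivial. For a commutative ring $k$, give $k[F]$ the involution
$\bar g=w(g)g^{-1}$. A \emph{form} over $k[F]$ is a finitely generated free right module $L$
with a nonsingular hermitian pairing $\lambda$, where
$\lambda(x\alpha,y\beta)=\bar\alpha\lambda(x,y)\beta$. Let $b(x,y)\in k$ be the coefficient of
$1$ in $\lambda(x,y)$. Then $b$ is symmetric, $b(xg,yg)=w(g)b(x,y)$, and
\[ \lambda(x,y)=\sum_{g\in F} b(x,yg^{-1})\,g. \]
The symbol $\perp$ refers to $b$. A form over $\Z[F]$ is \emph{odd} if some $b(x,x)$ is odd,
and \emph{even} otherwise. A vector or a submodule is \emph{isotropic} if $\lambda$ vanishes
identically on it.

A \emph{frame} of $L$ is a $k$-submodule $V$, spanned by a $k[F]$-basis of $L$, with
$\lambda(V,V)\subset k$. Thus $L$ has a frame exactly when it is extended from $k$. There are
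two basic ways to change a frame $V$.
\begin{itemize}
\item If $V=E\oplus U$ is an orthogonal decomposition and $g\in F$, then $Eg\oplus U$ is a
frame. We say that it is obtained by \emph{sliding} $E$ by $g$.
\item If $e\in V$ is isotropic, $c\in k$ and $g\in F$, then the \emph{transvection}
\[ x\mapsto x+c\,e\,(g-\bar g)\,\lambda(e,x) \]
is an isometry of $L$, so it takes $V$ to a frame.
\end{itemize}
Each move can be undone by a move of the same kind.

Let $k$ be a field. Then submodules of free $k[F]$-modules are free, of well-defined rank
\cite{Co}, \cite{Le}, and $GL_m(k[F])$ is generated by elementary and diagonal matrices (this
is also due to Cohn; see \cite{AD}). The units of $k[F]$ are the elements $cg$ with $c\neq0$,
since $F$ is orderable. If $J\subset L$ is a finitely generated submodule, then $J^\perp$ is
the kernel of a map from $L$ to a free module, so it is a direct summand. Therefore
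$\widehat J=J^{\perp\perp}$ is a free direct summand containing $J$. If $J$ is isotropic, then
$\widehat J\subset J^\perp=\widehat J^{\,\perp}$, so $\widehat J$ is isotropic too.

\begin{lemma}\label{exist}
Let $k$ be a field and $L$ a form over $k[F]$. Then $L$ has a frame. It may be chosen to
contain any given basis of an isotropic direct summand of $L$.
\end{lemma}

\begin{proof}
Consider the tree with vertex set $F$ in which $g$ is joined to $sg$ for each free generator
$s$. Deleting an edge divides the vertices into two \emph{half-trees} $h$ and $h^*$. The right
action of $F$ on half-trees is free, with finitely many orbits, and $h^*$ is never a translate
of $h$. Let $h(d)$ be the set of vertices at distance greater than $d$ from $h^*$.

Fix a basis of $L$. For $\Omega\subset F$, let $L(\Omega)$ be the space of vectors whose
coordinates are supported in $\Omega$, and define $L^\#(\Omega)$ in the same way using the
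dual basis. Then $L(\Omega)$ and $L^\#(F\smallsetminus\Omega)$ are each other's orthogonal
complements. It follows by linear algebra that
\begin{equation}\label{closed}
E^{\perp\perp}=E\quad\text{if $E$ contains some $L(\Omega)$ with finite codimension.}
\end{equation}
Also, there is a number $d_0$ such that $L(\Omega)\subset L^\#(\Omega')$ and
$L^\#(\Omega)\subset L(\Omega')$, where $\Omega'$ is the $d_0$-neighborhood of $\Omega$.

Define a \emph{system} $S$ to be a family of $k$-subspaces $S_h\subset L$, indexed by the
half-trees, such that
\begin{enumerate}
\item[(i)] $S_{hg}=S_hg$, and $S_h\subset S_{h'}$ whenever $h\subset h'$;
\item[(ii)] $S_h\perp S_{h^*}$;
\item[(iii)] there is a $d$ such that $L(h(d))\subset S_h$ for all $h$.
\end{enumerate}
An example is $S_h=L(h(d_0))$. In any system, $L(h(d))$ has finite codimension in
$L(h^*(d))^\perp$, and $S_h$ lies between these two spaces. By (iii), a given vector lies in
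$S_h$ for all but finitely many of the half-trees $h$ containing a given vertex. In particular:
\begin{enumerate}
\item[$(*)$] if $x\notin S_h$, then $h$ may be enlarged so that still $x\notin S_h$, but
$x\in S_{h'}$ for all $h'\supsetneq h$.
\end{enumerate}

Call $S$ \emph{complete} if $S_h=S_{h^*}^\perp$ for all $h$. Complete systems exist. Indeed,
if $x\in S_{h^*}^\perp\smallsetminus S_h$, enlarge $h$ as in $(*)$, which only increases
$S_{h^*}^\perp$. Replacing $S_{hg}$ by $S_{hg}+kxg$ for all $g$ then gives a larger system
with the same $d$. This can be done only finitely many times.

For a complete system put $I_h=S_h\cap S_{h^*}$ and $J(S)=\sum_h I_h$. The spaces $I_h$ are
finite-dimensional, so $J(S)$ is a finitely generated submodule. For any $h$ and $h'$, one of
$h,h^*$ is disjoint from one of $h',h'^*$, and hence $I_h\perp I_{h'}$. Thus $J(S)$ is
isotropic.

A frame $V$ gives a complete system $S_h=\bigoplus_{g\in h}Vg$ with $J(S)=0$. We claim that
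every complete system with $J(S)=0$ comes from a unique frame. Since
$(S_h+S_{h^*})^\perp=I_h=0$, (\ref{closed}) gives $L=S_h\oplus S_{h^*}$ for all $h$. Put
$V_g=\bigcap_{h\ni g}S_h$, so that $V_g=V_1g$. If $h_1,\dots,h_m$ are the components of the
complement of a finite subtree $\Omega$, there is an orthogonal decomposition
\[ L=\bigoplus_{g\in\Omega}V_g\ \oplus\ \bigoplus_{i=1}^m S_{h_i}. \]
For a single vertex this holds because the $S_{h_i}$ are mutually orthogonal and each of them
splits off orthogonally. The general case follows by adding one vertex at a time. When
$\Omega$ is a large ball, a given vector lies in every $S_{h_i^*}$, hence in the first sum. So
$L$ is the orthogonal direct sum of the spaces $V_1g$, and $V_1$ is the required frame.

We now prove the lemma by induction on the rank. If $L$ has no non-zero isotropic vector, any
complete system has $J(S)=0$ and gives a frame. Otherwise $L$ has a non-zero isotropic direct
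summand. Let $e_1,\dots,e_m$ be a basis of any such summand. Choose $y$ with
$\lambda(e_1,y)=1$ and $\lambda(e_i,y)=0$ for $i>1$. As $F$ has no element of order $2$, we
can write $\lambda(y,y)=c+\alpha+\bar\alpha$ with $c\in k$. Then $e_1$ and $y-e_1\alpha$ span
a frame of a nonsingular plane. The orthogonal complement of this plane contains
$e_2,\dots,e_m$, and the inductive hypothesis applies to it.
\end{proof}

\begin{lemma}\label{connect}
Let $k$ be a field and $L$ a form over $k[F]$. Any two frames of $L$ are related by a finite
sequence of slides and transvections.
\end{lemma}

\begin{proof}
Call two frames equivalent if they are so related, and write $R=k[F]$. We use induction on the
rank of $L$.

\emph{Step 1. Frames $V,V'$ containing the same isotropic vector $e\neq0$ are equivalent.}
Choose $y\in V$ and $y'\in V'$ with $\lambda(e,y)=\lambda(e,y')=1$, and let $U$ be the
orthogonal complement of $\langle e,y\rangle$ in $V$. Then $y'-y\in eR\oplus UR$. Given
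$u\in U$ and $g\in F$, slide $U$ by $g$, and in the new frame slide the orthogonal complement
of $\langle e,y+ug\rangle$ by $g^{-1}$. The resulting frame contains $e$ and $y+ug$, and the
orthogonal complement of these vectors in it agrees with $U$ modulo $eR$. Repeating this, we
may assume $y'=y+e\alpha$ with $\alpha\in R$.

Now $\alpha+\bar\alpha=\lambda(y',y')-\lambda(y,y)\in k$, so $\alpha$ is the sum of a constant
and of terms $c(g-\bar g)$. After transvections we may therefore assume that $V$ contains
$y'$. The orthogonal complements of $\langle e,y'\rangle$ in $V$ and in $V'$ are frames of the
same form of smaller rank. They are equivalent by induction, and the moves relating them
extend to moves relating $V$ and $V'$.

\emph{Step 2. Let $J\neq0$ be a finitely generated isotropic submodule. The frames which
contain a member of some basis of $\widehat J$ lie in a single class $[J]$.}
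By lemma \ref{exist} and step 1, the frames containing a member of one fixed basis exist and
are all equivalent. An elementary change of basis leaves some member fixed, so it preserves
this class. So does replacing a member $e$ by $ceg$, since a whole frame can be slid by $g$.
These changes generate the general linear group, which proves the claim. Note that $[J]=[J']$
if $J\subset J'$, because a basis of $\widehat J$ extends to a basis of $\widehat{J'}$.

\emph{Step 3.} Assign a class $[S]$ to each complete system: the class of the corresponding
frame if $J(S)=0$, and $[J(S)]$ otherwise. It remains to show that $[S]=[S']$ for any two
complete systems. We use induction on the sum, over the orbits of half-trees, of the finite
numbers $\dim S'_h/(S_h\cap S'_h)$. If the sum is zero, then $S=S'$ by completeness. Otherwise,
by $(*)$, there are $h$ and $x\in S'_h\smallsetminus S_h$ such that $x\in S_{h'}$ for all
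$h'\supsetneq h$. Define
\[ S^1_{hg}=S_{hg}+kxg,\qquad S^1_{h^*g}=S_{h^*g}\cap(xg)^\perp, \]
and let $S^1$ agree with $S$ on the other half-trees. We claim that
\begin{equation}\label{flip}
S_{h_1}+S^1_{h_1}\subset S_{h_2}\cap S^1_{h_2}\qquad\text{whenever } h_1\subsetneq h_2.
\end{equation}
The left side lies in $S_{h_2}$ by the choice of $x$. If $h_2=h^*g$, we must also check that
it is orthogonal to $xg$. Since $h_1^*\supsetneq hg$, the vector $xg$ lies in both $S_{h_1^*}$
and $S'_{h_1^*}$. It is therefore orthogonal to $S_{h_1}+S'_{h_1}$, which contains the left
side. This proves (\ref{flip}). Together with (\ref{closed}), it shows that $S^1$ is a
complete system. Since $S'_{h^*}\perp x$, passing from $S$ to $S^1$ lowers the sum by one. So
it suffices to prove that $[S]=[S^1]$.

If $x\perp I_h$, then $I_h\subset I^1_h$. If instead some $y\in I_h$ has $b(x,y)\neq0$, then
$I^1_h\subset I_h$: a vector $z+cx\in I^1_h$ with $z\in S_h$ is orthogonal to $y$, as is $z$,
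so $c=0$. Hence one of $J(S)$, $J(S^1)$ contains the other. If both are non-zero, step 2 gives
$[S]=[S^1]$.

The relation between $S$ and $S^1$, including (\ref{flip}), is symmetric under exchanging
$(S,h)$ with $(S^1,h^*)$. In the remaining case we may thus assume that $S$ comes from a frame
$V$. Translate $h$ so that its edge joins $1\notin h$ to $s\in h$. Applying (\ref{flip}) to
the complements of the other branches at $1$ gives $S^1_h\subset S_h\oplus V$. So
$S^1_h=S_h\oplus kv$ with $0\neq v\in V$. If $\lambda(v,v)\neq0$, then $S^1$ comes from the
frame obtained by sliding $kv$ by $s^{-1}$. If $\lambda(v,v)=0$, then $J(S^1)=vR$, and $[vR]$
is the class of $V$. In both cases $[S]=[S^1]$.
\end{proof}

Now let $L$ be a form over $\Lambda=\Z[F]$. For a prime $p$ write $\Lambda_p=\Z_{(p)}[F]$ and
$L_p=L\otimes\Z_{(p)}\subset L_\Q=L\otimes\Q$. Since $\lambda$ is nonsingular, a vector
$x\in L_\Q$ lies in $L_p$ if and only if $\lambda(x,L_p)\subset\Lambda_p$. If $V$ is a frame
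of $L_\Q$, then $A=V\cap L_p$ is a full $\Z_{(p)}$-lattice in $V$, and
\[ A\Lambda_p\subset L_p\subset A^\#\Lambda_p, \]
where $A^\#\subset V$ is the dual lattice. Call $V$ \emph{$p$-integral} if $A$ is unimodular,
that is, $A=A^\#$. In that case $L_p=A\Lambda_p$. Any frame is $p$-integral for all but
finitely many $p$.

\begin{lemma}\label{local}
For any prime $p$, any frame $V$ of $L_\Q$ can be made $p$-integral by finitely many slides of
lines.
\end{lemma}

\begin{proof}
Rational symmetric forms are diagonalizable, so every slide is a composition of slides of
lines. We use induction on the order of $A^\#/A$, where $A=V\cap L_p$. Suppose $A\neq A^\#$.
The Jordan decomposition gives an orthogonal sum $A=A'\oplus B$ and an integer $m\geq1$ such
that $\mu=p^{-m}\lambda$ is unimodular on $B$ and $p^{m-1}A'^\#\subset A'$. Thus $B$ is a frame
of the form $(B\Lambda_p,\mu)$ over $\Lambda_p$. Let $\overline L$ be the reduction of this
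form modulo $p$.

We first show that moves can be lifted. Let $B_1$ be a frame of $B\Lambda_p$, and apply a slide
or a transvection to its reduction. We claim that the result is the reduction of a frame $B_2$
of $B\Lambda_p$ such that $B_2\otimes\Q$ is obtained from $B_1\otimes\Q$ by slides. For a
slide, this holds because orthogonal decompositions of $B_1/pB_1$ lift to $B_1$.

Consider the transvection given by $e\neq0$, $c$ and $g$. Lift $c$ to $\Z_{(p)}$, and lift $e$
to a vector $v\in B_1$ with $a=\mu(v,v)\neq0$; note that $p$ divides $a$. Choose $z\in B_1$
with $\mu(v,z)=1$, and put $u=v-az$. Then $u$ also lifts $e$, and
\[ \mu(u,v)=0,\qquad d=\mu(u,u)=-a\,(1-a\mu(z,z))\neq0. \]
Slide the line $\Q v$ by $g^{-1}$. In the new rational frame, the vector $vg^{-1}+acu$ has
square $a(w(g)+ac^2d)\neq0$ and is orthogonal to $u-cd\,v\bar g$. Slide the line it spans by
$g$. The result is spanned by $v+ac\,ug$, by $u-cd\,v\bar g$, and by the orthogonal complement
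of $\langle u,v\rangle$ in $B_1\otimes\Q$. So it equals $\theta(B_1)\otimes\Q$, where
\[ \theta(x)=x+c\,\bigl(u\,g\,\mu(v,x)-v\,\bar g\,\mu(u,x)\bigr). \]
The map $\theta$ sends $B\Lambda_p$ into itself and reduces modulo $p$ to the given
transvection. Hence $\mu$ is $\Z_{(p)}$-valued and unimodular on $B_2=\theta(B_1)$. Then
$B_2\Lambda_p$ is an orthogonal summand of $B\Lambda_p$ with the same rational span, so the two
are equal. This proves the claim.

For $x\in L_p$ let $x_B\in p^{-m}B\Lambda_p$ be its component along $B$. Let
$J\subset\overline L$ be the image of $L_p$ under $x\mapsto p^mx_B$ mod $p$. For $x,y\in L_p$,
the condition on $A'$ gives
\[ \mu(p^mx_B,p^my_B)\equiv p^m\lambda(x,y)\equiv0\pmod p, \]
so $J$ is isotropic. Some frame of $\overline L$ contains a non-zero vector $e\in J^\perp$.
This is clear if $J=0$, and otherwise follows from lemma \ref{exist} applied to $\widehat J$.
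By lemma \ref{connect} and the claim, this frame is the reduction of a frame $B'$ of
$B\Lambda_p$ such that $V'=(A'\oplus B')\otimes\Q$ is obtained from $V$ by slides. Lift $e$ to
$e'\in B'$. For all $x\in L_p$,
\[ \lambda(e'/p,\,x)=p^{-1}\mu(e',p^mx_B)\in\Lambda_p, \]
so $e'/p\in L_p$. Thus $V'\cap L_p$ strictly contains $A'\oplus B'$. The latter has the same
index in its dual as $A$ does, so the inductive hypothesis applies to $V'$.
\end{proof}

The next statement is the key to both theorems.

\begin{proposition}\label{global}
Let $L\neq0$ be a form over $\Z[F]$. There are a frame of $L_\Q$ with an orthogonal
decomposition $U\oplus\Q v$, and elements $g_q\in F$, such that the frame $U\oplus\Q vg_q$ is
$q$-integral for every prime $q$. If $L$ is odd, one can arrange that the generator of
$\Q v\cap L$ has odd square.
\end{proposition}

\begin{proof}
Let ${\bf x}=(x_1,\dots,x_r)$ be a basis of a frame of $L_\Q$; one exists by lemma
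\ref{exist}. Call $\xi\in\Q^r$ \emph{admissible} if $v=\sum\xi_ix_i$ has $\lambda(v,v)\neq0$.
Sliding $\Q v$ by $g$ gives a frame with basis $\sigma_{\xi,g}({\bf x})$, whose members are
\[ x_i+v\,(g-1)\,\lambda(v,x_i)/\lambda(v,v). \]
In the new basis $\xi$ represents $vg$, so
\begin{equation}\label{compose}
\sigma_{\xi,g'}(\sigma_{\xi,g}({\bf x}))=\sigma_{\xi,gg'}({\bf x}).
\end{equation}
For a prime $q$, give $L_\Q$ the topology defined by the subgroups $q^jL_q$. Then
$\sigma_{\xi,g}({\bf x})$ is $q$-adically continuous in $(\xi,{\bf x})$. Among bases of frames,
spanning a $q$-integral frame is an open condition, because the unimodularity of the Gram
matrix of vectors in $L_q$ depends only on their classes modulo $qL_q$.

Let $G_q({\bf x})$ be the set of admissible $\xi$ such that $\sigma_{\xi,g}({\bf x})$ is
$q$-integral for some $g$. It is $q$-adically open in $\Q^r$, and it contains all admissible
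$\xi$ if ${\bf x}$ is $q$-integral. By (\ref{compose}),
\begin{equation}\label{persist}
\xi\in G_q({\bf x})\quad\Longrightarrow\quad \xi\in G_q(\sigma_{\xi,g}({\bf x}))
\ \text{ for all } g\in F.
\end{equation}
Call $q$ \emph{bad} for ${\bf x}$ if $G_q({\bf x})$ is empty. There are finitely many bad
primes.

We claim that for any prime $p$, the basis ${\bf x}$ can be made $p$-integral without creating
new bad primes. By lemma \ref{local}, some sequence
$\sigma_{\xi_1,t_1},\dots,\sigma_{\xi_m,t_m}$, with $t_i\in F$, makes it $p$-integral. By
continuity, there are $p$-adically open sets $O_i\ni\xi_i$ such that the sequence is still
defined, and still has this effect, when each $\xi_i$ is replaced by any $\eta_i\in O_i$.
Choose the $\eta_i$ one after another. If ${\bf y}$ is the basis reached after $i-1$ steps,
require that $\eta_i\in O_i$ and that $\eta_i\in G_q({\bf y})$ for every $q\neq p$ which is not
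bad for ${\bf y}$. All but finitely many of these conditions are automatic. The others are
non-empty open conditions at distinct primes, so by weak approximation they can be met
simultaneously. By (\ref{persist}), no prime $q\neq p$ becomes bad. This proves the claim.

Apply the claim to each bad prime in turn, and then to $p=2$. We get a $2$-integral basis
${\bf x}$ with no bad primes. By weak approximation again, some $\xi$ lies in all the sets
$G_q({\bf x})$, and we take $v=\sum\xi_ix_i$. No condition has been imposed at $2$. If $L$ is
odd, the frame contains a vector of $L_2$ whose square is a unit in $\Z_{(2)}$. We add the
$2$-adically open condition that $v$ be such a vector, which gives the last assertion.
\end{proof}

We turn to topology. For a nondegenerate integral lattice $A$, the finite group $A^\#/A$
carries a $\Q/\Z$-valued discriminant form. We normalize the sign of linking forms as follows.
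If an oriented rational homology sphere $Y$ bounds a simply-connected manifold $W$ with
intersection lattice $A$, then the boundary map $A^\#=H_2(W,Y)\to H_1(Y)$ induces an isometry
$A^\#/A\to H_1(Y)$. The following converse is a case of \cite{Bo}; we include the short proof.

\begin{lemma}\label{filling}
Let $Y$ be an oriented rational homology $3$-sphere and $A$ a nondegenerate integral lattice.
Every isometry $\phi\colon A^\#/A\to H_1(Y)$ arises in this way from a compact
simply-connected $4$-manifold.
\end{lemma}

\begin{proof}
Let $a_1,\dots,a_r$ be a basis of $A^\#$, and choose a framed link in $Y$ whose components
represent the classes $\phi(a_i)$. Attach $2$-handles along it to the inner side of a collar on
$Y$. This gives a cobordism $C$ from $Y$ to a $3$-manifold $\Sigma$. The cores identify
$H_2(C,Y)$ with $A^\#$, so $H_1(C)=0$ and $H_2(C)=A$ as a group. The rational intersection
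numbers of the cores are, up to sign, the rational linking numbers of the link. They agree with
the numbers $a_i\cdot a_j$ modulo $\Z$, and after changing crossings and framings they agree
exactly. Then $C$ has intersection lattice $A$, so $H_1(Y)\oplus H_1(\Sigma)\cong A^\#/A$ and
$\Sigma$ is a homology sphere. Cap it off with a contractible manifold \cite{F}. The result is
simply-connected because $\pi_1(\Sigma)\to\pi_1(C)$ is onto.
\end{proof}

\begin{proposition}\label{realize}
Every form $L$ over $\Z[F]$ is the intersection form of a twisted sum $N$ with the following
property: $N$ contains a compact simply-connected codimension zero submanifold $W$ such that
$H_2(W;\Z/2)\to H_2(N;\Z/2)$ is onto. If $L$ is odd, $W_2$ may be taken to have odd
intersection form.
\end{proposition}

\begin{proof}
If $L=0$, take the double of $H$, and let $W$ be a ball. Otherwise apply proposition
\ref{global}, and consider the integral lattices $A_1=U\cap L$ and $A_2=\Q v\cap L$. Then
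\[ A_1\Lambda\oplus A_2\Lambda\subset L\subset A_1^\#\Lambda\oplus A_2^\#\Lambda. \]
Let $T_i^q$ be the $q$-primary part of $T_i=A_i^\#/A_i$. The unimodular $\Z_{(q)}$-lattice
$(U\oplus\Q vg_q)\cap L_q$ generates $L_q$. It contains the localizations of $A_1$ and of
$A_2g_q$ as primitive sublattices, each the orthogonal complement of the other. It is therefore
obtained by gluing them along an isomorphism $\psi_q\colon T_1^q\to T_2^q$, which multiplies
the discriminant form by $-w(g_q)$. Since $L$ is determined by its localizations, it is the
preimage of the submodule of $(T_1\oplus T_2)\otimes\Lambda$ generated by the elements
\begin{equation}\label{glue}
a+\psi_q(a)\,g_q,\qquad a\in T_1^q.
\end{equation}

From now on $q$ ranges over the prime $2$ and the primes dividing $|T_2|$. Since $A_2$ has rank
one, the groups $T_1^q\cong T_2^q$ are cyclic. So there are oriented lens spaces $Y_q$ and
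isometries $\phi_q\colon T_1^q\to H_1(Y_q)$, where $Y_2=S^3$ if $|T_2|$ is odd. Lemma
\ref{filling} gives simply-connected manifolds $W_1,W_2$ with intersection lattices $A_1,A_2$
and
\[ \partial W_1=\sharp_q\,Y_q,\qquad \partial W_2=\sharp_q\,\bigl(-w(g_q)Y_q\bigr), \]
whose boundary maps are $\bigoplus\phi_q$ and $\bigoplus(-\phi_q\psi_q^{-1})$ respectively.

Choose disjoint balls $D_q\subset\partial H$, away from the basepoint. Join them to the
basepoint by two families of embedded arcs, the arcs within each family meeting only at the
basepoint. Thickening the balls together with either family gives two $3$-balls
$\Delta_1,\Delta_2\subset\partial H$, each containing all the $D_q$. Let $\widetilde\Delta_i$
be their lifts at the basepoint of the universal cover. We choose the homotopy classes of the
arcs so that the lift of $D_q$ contained in $\widetilde\Delta_1$ lies in
$\widetilde\Delta_2\,g_q$. An orientation of the universal cover orients $\Delta_1$ and
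$\Delta_2$ through these lifts, and the two induced orientations of $D_q$ differ by $w(g_q)$.

Form a $3$-manifold $P$ from $\partial H$ by replacing each $D_q$, oriented by $\Delta_1$, with
a punctured copy $Y_q^\circ$ of $Y_q$. This turns $\Delta_1$ into a punctured copy of
$\partial W_1$, and $\Delta_2$ into a punctured copy of $-\partial W_2$. So $P$ is identified
with the boundary of $X_i=H\,\natural\,W_i$ for both $i=1$ and $i=2$. Set
\[ N=X_1\cup (P\times[0,1])\cup X_2. \]
The two maps $\pi_1(P)\to\pi_1(X_i)=F$ coincide, since each is induced by the map
$P\to\partial H$ collapsing the lens spaces. Thus $\pi_1(N)=F$, with orientation character $w$,
and $N$ is a twisted sum. The orientations of the preferred lifts of $W_1$ and $W_2$ extend to
an orientation of the universal cover of $N$.

We compute the intersection form. Since $X_i$ is homotopy equivalent to a wedge of $W_i$ and
circles, we have $H_1(X_i;\Lambda)=0$, $H_2(X_i;\Lambda)=A_i\Lambda$, and by duality
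$H_2(X_i,P;\Lambda)=A_i^\#\Lambda$. Hence $H_2(P;\Lambda)\to H_2(X_i;\Lambda)$ is zero, and the
boundary map induces an isomorphism $\partial_i\colon T_i\otimes\Lambda\to H_1(P;\Lambda)$. The
exact sequence of the pair $(N,P\times[0,1])$ becomes
\[ 0\longrightarrow H_2(N;\Lambda)\longrightarrow A_1^\#\Lambda\oplus A_2^\#\Lambda
\xrightarrow{\ \partial_1+\partial_2\ } H_1(P;\Lambda). \]
For $a\in T_1^q$, the classes $\partial_1(a)$ and $\partial_2(\psi_q(a)g_q)$ lie in the same
lift of $Y_q^\circ$, where they equal $\phi_q(a)$ and $-\phi_q(a)$. Comparing with
(\ref{glue}), we get $H_2(N;\Lambda)=L$. The intersection form agrees with $\lambda$ on
$A_1\Lambda\oplus A_2\Lambda$, which contains $|T_2|\cdot L$. So it agrees with $\lambda$ on
all of $L$.

Finally, let $W=W_1\cup(Y_2^\circ\times[0,1])\cup W_2\subset N$. It is simply-connected. The
image of $H_2(W)\otimes\Lambda$ in $L$ contains $A_1\Lambda\oplus A_2\Lambda$. By naturality of
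the Mayer--Vietoris sequence, it maps onto the $2$-primary part of
$L/(A_1\Lambda\oplus A_2\Lambda)\cong H_1(P;\Lambda)$. So the cokernel of
$H_2(W)\otimes\Lambda\to L$ has odd exponent. Since $F$ is free,
$H_2(N;\Z/2)=L\otimes_\Lambda\Z/2$, and therefore $H_2(W;\Z/2)$ maps onto it.
\end{proof}

\noindent
{\em Proof of theorem} \ref{surgery}.
Let $F=\pi_1(X)$ and let $w$ be the orientation character. By \cite{Hi}, $L=\pi_2(X)$ is a
finitely generated free $\Lambda$-module, its intersection form $\lambda$ is nonsingular, and
$(F,w,\lambda)$ determines the homotopy type of $X$.

We recall the reasons, since they do not depend on $w$. Duality and $\operatorname{cd}F\leq1$
show that $\lambda$ is nonsingular and that $L$ is finitely presented. So $L$, being isomorphic
to its dual, is the kernel of a map of free modules. It is projective because $\Lambda$ has
global dimension $2$, and free by \cite{Ba}. The $k$-invariant vanishes, so the second
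Postnikov stage $K$ of $X$ depends only on $F$ and $L$. By \cite{BB}, $X$ is determined by $K$,
$w$ and the image of its fundamental class in $H_4(K;\Z^w)=\Gamma(L)\otimes_\Lambda\Z^w$, where
$\Gamma(L)$ is the group of symmetric tensors in $L\otimes_\Z L$. Since $F$ has no $2$-torsion,
it permutes the standard basis of $\Gamma(L)$ freely. Hence a class in $H_4(K;\Z^w)$ is
determined by its cap product map $H^2(K;\Lambda)\to L$. For the fundamental class, this map is
the inverse of the adjoint of $\lambda$.

It follows that $X$ is homotopy equivalent to the manifold $N$ of proposition \ref{realize}.
This is the first assertion, and in proving the second we may assume $X=N$.

Normal bordism classes of degree $1$ normal maps to $N$ correspond to $[N,G/TOP]$, and
similarly for $W$ relative to its boundary. There is a $5$-connected map
$G/TOP\to K(\Z/2,2)\times K(\Z,4)$; see \cite{KT} for these facts. Extending normal maps from
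$W$ to $N$ by the identity therefore corresponds to the map
\[ H^2(W,\partial W;\Z/2)\times H^4(W,\partial W;\Z)\longrightarrow
H^2(N;\Z/2)\times H^4(N;\Z). \]
It is onto: on the first factor by duality and proposition \ref{realize}, and on the second
because $H^4(N;\Z)$ is generated by a class supported in a ball. So we may assume that $f$ is
the extension of a normal map $f_0\colon M_0\to W$ which is a homeomorphism on the boundary.
Let $j\in L_4(\Z)=\Z$ be the surgery obstruction of $f_0$. Its image in $L_4(\Z[F],w)$ is the
obstruction of $f$, which is zero.

If $w$ is trivial, then $L_4(\Z)\to L_4(\Z[F])$ is split injective, and $j=0$. If $w$ is
non-trivial, there is a homomorphism $F\to\Z$ whose reduction modulo $2$ is $w$. For the
infinite cyclic group with non-trivial orientation character, the map
$L_4(\Z)\to L_4(\Z[\Z],w)\cong\Z/2$ is reduction modulo $2$ \cite[Chapter 12]{W}. So $j$ is
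even. Take the connected sum of $f_0$ with $|j|$ suitably oriented copies of the normal map
from the $E_8$-manifold to $S^4$. This kills the obstruction of $f_0$. It changes the normal
invariant of $f$ by $j$ times the generator of $H^4(N;\Z)=\Z/2$, that is, not at all. So we may
assume $j=0$ in this case as well.

By simply-connected surgery \cite{F}, \cite[\S 11.3]{FQ}, the map $f_0$ is normally bordant,
relative to the boundary, to a homotopy equivalence. Extending by the identity over the
complement of $W$ gives a normal bordism from $f$ to a homotopy equivalence. \qed

\bigskip
\noindent
{\em Proof of theorem} \ref{splitting}.
The first assertion is part of proposition \ref{realize}. Now let $w$ be trivial. The
intersection form and the Kirby--Siebenmann invariant are invariants of $s$-cobordism. In a
closed oriented $4$-manifold with free fundamental group, every class in the second homology
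mod $2$ is spherical. So the manifold is spin exactly when its form $\lambda$ is even, and then
$\kappa=\operatorname{sign}(\lambda\otimes\Z)/8$ mod $2$ \cite[\S 10.2]{FQ}.

Every pair $(\lambda,\kappa)$ allowed by the theorem is realized by a twisted sum. For even
$\lambda$ this is proposition \ref{realize}. For odd $\lambda$, take $N$ with $W_2$ odd. By
\cite[\S 10.4]{FQ}, there is a manifold $*W_2$ with the opposite Kirby--Siebenmann invariant,
and a homotopy equivalence $*W_2\to W_2$ which is a homeomorphism on the boundary. Replacing
$W_2$ by $*W_2$ gives a twisted sum with the same form and the other value of $\kappa$.

It remains to see that $(\lambda,\kappa)$ determines the $s$-cobordism class. We use
\cite[Theorem C]{HKT}. It applies to a group $\pi$ with a finite aspherical presentation
complex, provided that $\operatorname{Wh}(\pi)=0$ and that the $L$-theory assembly map is
injective in degree $4$ and surjective in degree $5$. It states that for closed oriented
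$4$-manifolds with fundamental group $\pi$ and equal Kirby--Siebenmann invariants, any isometry
of intersection forms preserving the $w_2$-type is realized by an $s$-cobordism. Free groups
satisfy these hypotheses \cite{Wd}, \cite{Ca}. Since $H^2(F;\Z/2)=0$, the $w_2$-type is
determined by the parity of the form. This gives the bijection, and shows that every closed
orientable $4$-manifold with fundamental group $F$ is $s$-cobordant to one of the twisted sums
constructed above. \qed

\end{document}
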